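# Local times of Weierstrass functions and absolute continuity of analytic fat solenoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Weierstrass-type function $W(x)=\sum_{k\ge0}\lambda^k\phi(b^kx)$, with integer $b\ge2$, $1/b<\lambda<1$ and $\phi$ real analytic and periodic, has a local time whenever it is not itself real analytic. This covers the classical Weierstrass functions with these parameters. The local time is in $L^p$ for some $p>1$ and is positive almost everywhere on the range of $W$, and almost every level in the range has a preimage of dimension $1+\log_b\lambda$. We also prove that the SRB measure of the skew product $(x,y)\mapsto(bx,\gamma y+\psi(x))$, with $1/b<\gamma<1$ and $\psi$ real analytic, is either carried by an analytic graph or absolutely continuous. Both proofs involve scalings that resemble the unbalanced anisotropic scaling of Pilipauskaitė and Surgailis (2022). The paper extends Tsujii (2001) and Shen (2018) on absolute continuity, and Ren and Shen (2021) and Ren (2024) on dimension.

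## 1. Introduction

This paper concerns the absolute continuity of two measures generated by the map $x\mapsto bx \pmod 1$, where $b\ge2$ is an integer.

The first is the *occupation measure* of the Weierstrass-type function

$$W(x):=\sum_{k=0}^\infty\lambda^k\phi(b^kx),\qquad \lambda=b^{-\alpha},\quad 0<\alpha<1, \tag{1.1}$$

where $\phi$ is $1$-periodic. It is the image under $W$ of Lebesgue measure on $[0,1]$. Its density, if there is one, is the *local time* of $W$. The classical case is $\phi(x)=\cos2\pi x$.

The second is the *SRB measure* $\vartheta$ of the skew product

$$T(x,y):=(bx,\ \gamma y+\psi(x)),\qquad (x,y)\in(\mathbb R/\mathbb Z)\times\mathbb R,\quad 1/b<\gamma<1 . \tag{1.2}$$

The attractor of $T$ is called a *fat solenoid*. The two objects are related. For $\psi=\phi'$ and $\gamma=1/(b\lambda)$, the fibres of $\vartheta$ give the distribution of the slope of the smooth part of $W$ seen after a zoom [11].

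The question of which explicit nowhere differentiable functions have local times goes back to the survey of Geman and Horowitz [6]. For functions such as (1.1), local times and the dimension of level sets have been obtained in the *prevalent* case [1, 3]. Such results do not apply to any given function. For a given $\phi$, the main advances concern the graph. Its Hausdorff dimension is $2-\alpha$ in the classical case, by Barański, Bárány and Romanowska [2] for part of the parameters and by Shen [16] for all of them. Ren and Shen [15] proved the same for every analytic $\phi$ for which $W$ is not analytic.

For (1.2), Tsujii [17] proved that $\vartheta$ has a square integrable density for generic $\psi$. Shen [16] proved this for $\psi$ a multiple of $\sin 2\pi x$, and for more general $\psi$ when $\gamma$ is close to $1$. Ren [14] showed that for analytic $\psi$ the measure $\vartheta$ either lies on an analytic graph or has dimension $2$.

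Full dimension does not imply absolute continuity. To our knowledge, both absolute continuity problems have remained open for general analytic data, and the first also for the classical family. The main results of this paper settle them.

- If $\psi$ is analytic and $\vartheta$ does not lie on an analytic graph, then $\vartheta$, and each one of its fibres, has a density in $L^p$ for some $p>1$ (Theorem 1).
- If $\phi$ is analytic and $W$ is not, then $W+g$ has an $L^p$ local time for every $g$ that is Hölder of some order $\beta>\alpha$. The local time is positive a.e. on the range, and a.e. level set in the range has dimension $1-\alpha$ (Theorem 2).

Let us explain the method. Pilipauskaitė and Surgailis [13] examine a random field on small rectangles $\delta\times\delta^\kappa$, treating $\kappa$ as a free parameter. There is one *well-balanced* value $\kappa_0$ at which the structure of the field reproduces itself. At the *unbalanced* values $\kappa\ne\kappa_0$ the field degenerates in one direction: it becomes linear with a random slope, or splits into independent parts. We use no theorem from [13], but we borrow its terms for two similar scalings, shown in Table 1. In both cases the degeneration separates two effects that are entangled at the well-balanced ratio.

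| Object | Well-balanced $\kappa_0$ | Ratio used | Degeneration |
|---|---|---|---|
| Value and slope of the curves forming the solenoid | $\log(b/\gamma)/\log(1/\gamma)>1$ | $\kappa\le1/2$ | The first digits fix the slope, and later digits move only the value |
| Graph of $W$ | $\alpha<1$ | $\kappa=3/2$ | The smooth part becomes a line whose random slope is independent of the rough part |

*Table 1. The two unbalanced scalings.*

The other main ingredient is an elementary observation (Proposition 2). Among the places where two analytic curves nearly meet, only a polynomially small fraction are places where they are also nearly tangent. The first scaling in Table 1 turns this into a strict improvement of any non-concentration exponent below $1$.

Several further ideas come from elsewhere. The splitting of pairs of curves into tangent and transversal ones is Tsujii's [17]. The passage from slopes to the graph of $W$ is due to Ledrappier [11]; see also Keller [10]. Proposition 1 is essentially the dichotomy of [15], and Proposition 4 is a large deviation form of local entropy averages [8]. Stepwise improvement of an exponent appears in [12]. Linearizing below the square root scale and discarding a bad part in $L^1$ are devices from work on distance sets [9, 7]; see [5] for recent results on positive measure. The averaging over slopes in Sec. 6 is a form of Falconer's projection estimate [4].

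The paper is organized as follows. Sec. 2 contains the assumptions and preliminary facts, and Sec. 3 gives examples. Sec. 4 proves the non-concentration estimate on which both theorems depend. Sec. 5 treats the SRB measure and Sec. 6 treats local times. Sec. 7 contains concluding comments.

**Notation.** $C$ and $c$ are positive constants that may change from line to line. They never depend on a scale parameter, a point or a word. We write $|B|$ for Lebesgue measure, $I(\cdot)$ for an indicator, $\mathrm e(t):=e^{2\pi it}$, and $[g]_\beta$ for the $\beta$-Hölder seminorm on $[0,1]$. Primes on functions denote derivatives.

## 2. Assumptions and preliminaries

Fix an integer $b\ge2$ and $\gamma\in(1/b,1)$.

**Assumption (A).** The function $\psi:\mathbb R\to\mathbb R$ is real analytic and $1$-periodic.

**Assumption (N).** There is no real analytic $1$-periodic $V$ such that $\psi(x)=V(bx)-\gamma V(x)$.

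Let $\Lambda:=\{0,\dots,b-1\}$. For a word $w=(w_1,w_2,\dots)$ with letters in $\Lambda$, put

$$[w]_k:=\sum_{i=1}^kw_ib^{i-1},\qquad x_k=x_k(w):=\frac{x+[w]_k}{b^k},\qquad S_n(x,w):=\sum_{k=1}^n\gamma^{k-1}\psi(x_k),$$

and $S:=S_\infty$. With $\sigma$ the left shift,

$$S_n(x,w)=S_i(x,w)+\gamma^iS_{n-i}(x_i,\sigma^iw),\qquad 0\le i\le n\le\infty,\quad i<\infty. \tag{2.1}$$

Fix $A\ge1$ that bounds all $S_n$, $n\le\infty$, together with their first two $x$-derivatives.

Under the probability $\mathrm P$, the point $x$ is uniform on $[0,1]$, the letters of $w$ and $w'$ are uniform on $\Lambda$, and all of these are independent. Then $x_k(w)$ is uniform on $[0,1]$ and independent of $(\sigma^kw,w')$. Put

$$\Delta(x)=\Delta_{w,w'}(x):=S(x,w)-S(x,w').$$

Let $\vartheta_x$ be the law of $S(x,w)$ for fixed $x$. The SRB measure of (1.2) is $\vartheta(dx,dy)=dx\,\vartheta_x(dy)$, see [17].

Write $\hat\psi(j)$ for the Fourier coefficients of $\psi$, and set $\hat\psi(r):=0$ for $r\notin\mathbb Z$.

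**Proposition 1.** *Let (A) hold. Then (N) is equivalent to*

$$\sum_{k\ge0}\gamma^k\hat\psi(jb^k)\ne0\quad\text{for some integer } j \text{ not divisible by } b. \tag{2.2}$$

*If (N) holds, then $\Delta_{w,w'}$ is non-constant on $[0,1]$ for all infinite words $w\ne w'$. If (N) fails, then $S(x,w)=V(x)$ for all $w$.*

*Proof.* Expanding $\psi$ gives the absolutely convergent series

$$S(x,w)=\sum_{r\in\mathbb Z[1/b]}a(r)\,\mathrm e(r[w]_{k(r)})\,\mathrm e(rx),\qquad a(r):=\sum_{k\ge1}\gamma^{k-1}\hat\psi(rb^k),$$

where $k(r)$ is any $k$ with $rb^k\in\mathbb Z$. For $r\notin\mathbb Z$ we have $a(r/b)=\gamma a(r)$. The sum in (2.2) is $a(j/b)$. Hence (2.2) fails exactly when $a$ vanishes off $\mathbb Z$.

In that case $S(\cdot,w)$ is a periodic analytic function $V$ that does not depend on $w$. By (2.1) with $i=1$ and $w_1=0$, we get $V(bx)=\psi(x)+\gamma V(x)$, so (N) fails. Conversely, if (N) fails, the series for $S$ telescopes to $V$, and $a$ vanishes off $\mathbb Z$.

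Now let (2.2) hold, so that $a(j/b^k)\neq0$ for all $k\ge1$. Suppose that $\Delta_{w,w'}$ is constant on $[0,1]$. By analyticity it is constant on $\mathbb R$. Uniqueness of the coefficients of an almost periodic function shows that $b^k$ divides $j([w]_k-[w']_k)$ for every $k$. Given $l$, the number $b^l$ divides $b^k/\gcd(b^k,j)$ once $k$ is large. Thus $[w]_l=[w']_l$ for every $l$, that is, $w=w'$. ∎

Let $\mathcal F:=\{\Delta_{w,w'}:w_1\ne w_1'\}$.

**Proposition 2.** *Let (A) and (N) hold. There are $d\in\mathbb N$, $\eta\in(0,1)$ and $C$ with the following property. For every $D\in\mathcal F$, the derivative $D'$ has at most $d$ zeros in $[0,1]$, and for every $\delta>0$,*

$$\big|\{x\in[0,1]:|D(x)|\le\delta,\ |D'(x)|\le\delta\}\big|\le C\delta^\eta\,\big|\{x\in[0,1]:|D(x)|\le2\delta\}\big|. \tag{2.3}$$

*Proof.* The functions $S(\cdot,w)$ are bounded and holomorphic in a common strip around $\mathbb R$, and they depend continuously on $w$ in the uniform norm. So $\mathcal F$ is compact. By Proposition 1 it contains no constant.

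Given $D_0\in\mathcal F$, choose a contour around $[0,1]$ in the strip on which $D_0'\neq0$. For $D$ near $D_0$, let $P$ be the monic polynomial whose roots are the zeros of $D'$ inside the contour. By Hurwitz's theorem, its degree is constant and its roots stay away from the contour. The function $D'/P$ has no zeros inside, and its modulus is bounded above and below on the contour. The same bounds hold inside, by the maximum principle.

By compactness there are $d\ge1$ and $C_0$ such that each $D\in\mathcal F$ has a monic polynomial $P$ of degree at most $d$ with

$$C_0^{-1}|P|\le|D'|\le C_0|P|\quad\text{on }[0,1].$$

This gives the bound on the number of zeros.

Put $\eta:=1/(d(d+2))$. It suffices to prove (2.3) for small $\delta$. The set $B$ on the left of (2.3) is contained in $\{x\in[0,1]:|P|\le C_0\delta\}$. The latter set is a union of at most $d$ intervals, each of length at most $C\delta^{1/d}$.

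Let $J$ be one of these intervals that meets $B$ and has positive length. Let $J^*$ be its concentric dilate by the factor $R:=\delta^{-\eta}$, intersected with $[0,1]$. Lagrange interpolation at $d+1$ equally spaced points of $J$ gives $|P|\le CR^d\delta$ on $J^*$. Therefore, on $J^*$,

$$|D|\le\delta+CR^d\delta\cdot R|J|\le\delta+C\delta^{1+\eta}\le2\delta .$$

Since $|J^*|\ge R|J|/2$, we get $|J|\le2\delta^\eta|\{x\in[0,1]:|D|\le2\delta\}|$. Summing over $J$ proves (2.3). ∎

Suppose that $w$ and $w'$ first differ at position $k+1$. Then (2.1) gives

$$\Delta_{w,w'}(x)=\gamma^kD(x_k),\qquad D:=\Delta_{\sigma^kw,\sigma^kw'}\in\mathcal F. \tag{2.4}$$

So every $\Delta$ has at most $d+1$ intervals of monotonicity in $[0,1]$. Consequently, for all $\delta,\tau>0$,

$$|\{x\in[0,1]:|\Delta(x)|\le\delta,\ |\Delta'(x)|>\tau\}|\le2(d+1)\delta/\tau. \tag{2.5}$$

Next we give a criterion for absolute continuity. Fix a probability density $\varphi\in C_c^\infty(\mathbb R)$. Put $\chi(y):=2\varphi(2y)-\varphi(y)$ and $\chi_N(y):=N\chi(Ny)$ for real $N>0$. For a finite measure $\mu$ on $\mathbb R$, define

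$$\|\mu\|_{(N)}:=\|\chi_N*\mu\|_{L^1}\le2\mu(\mathbb R).$$

This quantity is subadditive and invariant under translations. The image of $\mu$ under $y\mapsto\varrho y$, $\varrho>0$, has $\|\cdot\|_{(N)}$ equal to $\|\mu\|_{(\varrho N)}$. Further, let $\mu,\tilde\mu$ be the images of one finite measure under two functions whose difference has oscillation at most $\varepsilon$. Then

$$\big|\|\mu\|_{(N)}-\|\tilde\mu\|_{(N)}\big|\le CN\varepsilon\,\mu(\mathbb R). \tag{2.6}$$

Since $\int\chi=0$, we have $\int\chi(y+z)\chi(z)\,dz=\Psi''(y)$ for some $\Psi\in C_c^\infty(\mathbb R)$. Hence

$$\|\chi_N*\mu\|_{L^2}^2=\iint N\Psi''(N(y-y'))\,\mu(dy)\mu(dy'). \tag{2.7}$$

**Proposition 3.** *Let $\mu$ be a probability measure with $\|\mu\|_{(N)}\le BN^{-c}$ for all $N\ge1$. Then $\mu$ has a density $f$, and $\|f\|_p\le C(B,c,p)$ for $1<p<1+c$.*

*Proof.* In the weak sense, $\mu=\varphi*\mu+\sum_{j\ge0}\chi_{2^j}*\mu$. Since $\|\chi_N*\mu\|_\infty\le CN$, we have $\|\chi_N*\mu\|_p^p\le CBN^{p-1-c}$. So the series converges in $L^p$. ∎

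## 3. Examples of admissible functions

**3.1 Weierstrass-type functions.** Let $\phi$ be real analytic and $1$-periodic. Put $\psi:=\phi'$ and $\gamma:=1/(b\lambda)=b^{\alpha-1}\in(1/b,1)$.

*If $W$ in (1.1) is not real analytic, then (N) holds.* Indeed, suppose that $\phi'=V(b\,\cdot)-\gamma V$. Then $V$ has mean zero, so there is a periodic analytic $U$ with $U'=-\gamma V$. The function $U-\lambda U(b\,\cdot)$ has derivative $\phi'$. The series (1.1) therefore telescopes, and $W-U$ is constant.

**3.2 The classical functions.** For $\phi(x)=\cos2\pi x$ or $\sin 2\pi x$, the sum in (2.2) with $j=1$ equals $\hat\psi(1)\neq0$. So (N) holds for all $b\ge2$ and all $\lambda\in(1/b,1)$.

**3.3 A fixed non-constant $\psi$.** For some $j$ not divisible by $b$, the sum in (2.2) is a nonzero entire function of $\gamma$. So (N) fails for at most finitely many $\gamma\in(1/b,1)$, as in [14, 15].

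## 4. A class of words on which $S$ is almost uniformly spread

Assumptions (A) and (N) are in force throughout this section.

**Definition 1.** Let $0\le s<1$. We say that property $\mathcal P(s)$ holds if there are sets $G_n\subset\Lambda^n$ and constants $C,c>0$ such that $\mathrm P(w\notin G_n)\le Ce^{-cn}$ and

$$\mathrm P\Big(w\in G_n,\ \int S_n(u,w)\,\rho(du)\in J\Big)\le C(1+\gamma^{-n}|J|)\,\gamma^{ns} \tag{4.1}$$

for all $n$, all probability measures $\rho$ on $[0,1]$ and all intervals $J$. Here $w\in G_n$ means $(w_1,\dots,w_n)\in G_n$.

Property $\mathcal P(0)$ is trivial. It is essential that $G_n$ does not depend on $\rho$.

Write $w_{(i,j]}:=(w_{i+1},\dots,w_j)$. By (2.1), property $\mathcal P(s)$ implies that for fixed $u\in[0,1]$ and $i\le j$,

$$\mathrm P\big(w_{(i,j]}\in G_{j-i},\ S(u,w)\in J\ \big|\ w_1,\dots,w_i\big)\le C(1+\gamma^{-j}|J|)\,\gamma^{(j-i)s}. \tag{4.2}$$

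The same bound holds if the letters of $w$ after position $j$ are altered in any way, because this changes $S$ by at most $2A\gamma^j$.

We first show that an estimate averaged over $x$ implies the uniform estimate (4.1).

**Proposition 4.** *Let $0<s'\le1$. Suppose that there are measurable sets $\mathcal G_n$ of infinite words such that $\mathrm P(w\in\mathcal G_n)\to1$ and, for every $K>0$,*

$$\mathrm P(w\in\mathcal G_n,\ |\Delta(x)|\le K\gamma^n)\le C_K\gamma^{ns'}. \tag{4.3}$$

*Then $\mathcal P(s)$ holds for every $0\le s<s'$.*

*Proof.* Choose $s_1\in(s,s')$ and $\varepsilon\in(0,1)$ with $(1-\varepsilon)s_1\ge s$. Put $K_0:=4A+2$. For $u\in\Lambda^L$ let $z(u):=[u]_L/b^L$. Call a pair $(u,v)\in\Lambda^L\times\Lambda^L$ *sparse* if

$$b^{-L}\#\{v'\in\Lambda^L:|S_L(z(u),v)-S_L(z(u),v')|\le K_0\gamma^L\}\le\gamma^{Ls_1}.$$

Put $\pi(x,w):=\mathrm P(|\Delta(x)|\le(K_0+4A)\gamma^L\mid x,w)$. By (4.3) and Markov's inequality, $\mathrm P(\pi(x,w)>\gamma^{Ls_1})\to0$ as $L\to\infty$.

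Let $u$ be determined by $x\in z(u)+[0,b^{-L})$, and let $v:=w_{(0,L]}$. Then $(u,v)$ is uniformly distributed. Since $b^{-L}\le\gamma^L$, we have $|S(x,w)-S_L(z(u),v)|\le2A\gamma^L$, and likewise for $w'$. So $\pi(x,w)\le\gamma^{Ls_1}$ implies that $(u,v)$ is sparse. We may therefore fix $L$ such that a uniform pair is sparse with probability at least $1-\varepsilon/2$.

Cut $w\in\Lambda^n$ into $q:=\lfloor n/L\rfloor$ blocks $v^1,\dots,v^q$ of length $L$ and a remainder. We may assume $q\ge3$. Let $G_n$ consist of the words for which at least $(1-\varepsilon)(q-1)$ of the pairs $(v^{i-1},v^i)$, $2\le i\le q$, are sparse. The pairs with even $i$ are independent, and so are those with odd $i$. Hoeffding's inequality gives $\mathrm P(w\notin G_n)\le Ce^{-cn}$.

Fix $\rho$ and $y\in\mathbb R$, and let

$$E:=\Big\{w\in\Lambda^n:\Big|\int S_n(u,w)\rho(du)-y\Big|\le\gamma^n\Big\}.$$

Given $v^1,\dots,v^{i-1}$ with $2\le i\le q$, call a block $v$ *admissible* if some word of $E$ begins with $v^1\cdots v^{i-1}v$.

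For every $u\in[0,1]$, the point $u_{(i-1)L}(w)$ lies within $b^{-L}$ of $z(v^{i-1})$. By (2.1),

$$\int S_n\,d\rho=\int S_{(i-1)L}\,d\rho+\gamma^{(i-1)L}\big(S_L(z(v^{i-1}),v^i)+e\big),\qquad|e|\le2A\gamma^L.$$

Hence the values of $S_L(z(v^{i-1}),\cdot)$ at any two admissible blocks differ by at most $K_0\gamma^L$. So if some admissible block forms a sparse pair with $v^{i-1}$, then the admissible blocks have total probability at most $\gamma^{Ls_1}$.

Let $n_i$ be the number of sparse pairs among the first $i$ blocks, and put

$$Z_i:=\gamma^{-Ls_1n_i}\,I(\text{some word of }E\text{ begins with }v^1\cdots v^i).$$

By the preceding paragraph, $(Z_i)_{1\le i\le q}$ is a supermartingale, and $Z_1\le1$. Therefore

$$\mathrm P(w\in E\cap G_n)\le\gamma^{Ls_1(1-\varepsilon)(q-1)}\le C\gamma^{ns}.$$

Covering $J$ by intervals of length $2\gamma^n$ gives (4.1). Proposition 4 is proved. ∎

The next result estimates the joint law of $(\Delta,\Delta')$ on the boxes $\gamma^n\times\gamma^m$. This is the first scaling of Table 1.

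**Proposition 5.** *There are $\xi\in(0,1/2]$ and $\theta\in(0,1]$, depending only on $b,\gamma,\psi$, with the following property. Let $\mathcal P(s)$ hold and let $m\le n$. Put $\ell:=\lfloor\xi m\rfloor$ and*

$$\mathcal G_{m,n}:=\{w:\ w_{(\ell,m]}\in G_{m-\ell},\ \ w_{(m,n]}\in G_{n-m}\}.$$

*Then for every $K\ge1$,*

$$\mathrm P\big(w\in\mathcal G_{m,n},\ |\Delta(x)|\le K\gamma^n,\ |\Delta'(x)|\le K\gamma^m\big)\le C_K\,\gamma^{ns+\theta m}. \tag{4.4}$$

*Proof.* With $\eta$ from Proposition 2, choose $\xi\in(0,1/2]$ such that $(b/\gamma)^{3\xi}\le\gamma^{-\eta/2}$. Put

$$\theta:=\min\Big\{\frac\eta3,\ \frac{\xi\log(b\gamma)}{\log(1/\gamma)}\Big\}.$$

This is positive because $b\gamma>1$.

Let $\bar w,\bar w'$ be obtained from $w,w'$ by replacing all letters after position $m$ with $0$. Put $\bar\Delta:=\Delta_{\bar w,\bar w'}$ and $K':=K+4A$. By (2.1), the event in (4.4) is contained in

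$$B:=\{w_{(\ell,m]}\in G_{m-\ell},\ |\bar\Delta(x)|\le K'\gamma^m,\ |\bar\Delta'(x)|\le K'\gamma^m\}.$$

The event $B$ is determined by $x$, $w'$ and $w_1,\dots,w_m$. Condition on these variables and apply (4.2) with $(i,j)=(m,n)$. This bounds the left side of (4.4) by $C\gamma^{(n-m)s}\mathrm P(B)$. It remains to show that

$$\mathrm P(B)\le C\gamma^{m(s+\theta)}. \tag{4.5}$$

We distinguish two cases, according to where $w$ and $w'$ first differ.

*Case 1: $w$ and $w'$ agree in the first $\ell$ letters.* This has probability $b^{-\ell}$. Condition on $x,w',w_1,\dots,w_\ell$, and apply (4.2) with $(i,j)=(\ell,m)$. The contribution to $\mathrm P(B)$ is at most

$$Cb^{-\ell}\gamma^{(m-\ell)s}\le C(b\gamma)^{-\ell}\gamma^{ms}\le C\gamma^{m(s+\theta)}.$$

*Case 2: $w$ and $w'$ first differ at position $k+1\le\ell$.* Put $D:=\Delta_{\sigma^k\bar w,\sigma^k\bar w'}$. By (2.4), on $B$ we have

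$$|D(x_k)|\le\delta,\qquad|D'(x_k)|\le\delta,\qquad\text{where }\delta:=K'\gamma^m(b/\gamma)^\ell.$$

We now drop the requirement that the first $k$ letters agree. We keep the requirement $w_{k+1}\ne w'_{k+1}$, which ensures that $D\in\mathcal F$.

The point $x_k=x_k(w)$ is uniform and independent of $(\sigma^kw,w')$. Both $D$ and $w_{(\ell,m]}$ are functions of the latter pair. Applying (2.3) conditionally on that pair bounds the contribution of this $k$ by

$$C\delta^\eta\,\mathrm P\big(w_{(\ell,m]}\in G_{m-\ell},\ |D(x_k)|\le2\delta\big).$$

Now condition on $x_k$ and $w'$, and apply (4.2) to the word $\sigma^kw$ with $(i,j)=(\ell-k,m-k)$. The last probability is at most

$$C(1+\gamma^{-m}\delta)\gamma^{(m-\ell)s}\le C(b/\gamma)^{2\ell}\gamma^{ms}.$$

Also $\delta^\eta\le C\gamma^{m\eta}(b/\gamma)^\ell$. Summing over $k<\ell$ gives at most

$$Cm\,\gamma^{m(s+\eta)}(b/\gamma)^{3\ell}\le Cm\,\gamma^{m(s+\eta/2)}\le C\gamma^{m(s+\theta)}.$$

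This proves (4.5) and the proposition. ∎

**Corollary 1.** *Property $\mathcal P(s)$ holds for every $s<1$.*

*Proof.* Suppose that $\mathcal P(s)$ holds. Take $m:=\lfloor n(1-s)/2\rfloor$ and $\mathcal G_n:=\mathcal G_{m,n}$. Then $\mathrm P(w\in\mathcal G_n)\to1$. By (4.4) and (2.5),

$$\mathrm P(w\in\mathcal G_n,\ |\Delta(x)|\le K\gamma^n)\le C_K(\gamma^{ns+\theta m}+\gamma^{n-m})\le C_K\gamma^{ns'},\qquad s':=s+\frac{\theta(1-s)}2 .$$

By Proposition 4, $\mathcal P(s+\theta(1-s)/4)$ holds. The constant $\theta$ does not depend on $s$. Starting from $s=0$ and iterating, we obtain exponents that tend to $1$. Finally, $\mathcal P(s)$ implies the same property for all smaller exponents. ∎

## 5. Absolute continuity of the SRB measure

**Theorem 1.** *Let $b\ge2$ be an integer, let $1/b<\gamma<1$, and let $\psi$ satisfy (A).*

*(i) If (N) fails, then $\vartheta$ is carried by the graph of a real analytic function.*

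*(ii) If (N) holds, then there is $p>1$ such that every $\vartheta_x$, $x\in[0,1]$, has a density, and the $L^p$ norms of these densities are bounded in $x$. In particular, $\vartheta$ has a density in $L^p$, and the attractor of $T$ has positive area.*

*Proof.* Part (i) is contained in Proposition 1. For (ii), by Proposition 3 it suffices to show that

$$\sup_{x\in[0,1]}\|\vartheta_x\|_{(N)}\le CN^{-c},\qquad N\ge1. \tag{5.1}$$

We may assume that $N$ is large.

*Step 1: the average over $x$.* Choose $n$ with $\gamma^{-n}\le N<\gamma^{-n-1}$. Put $m:=\lfloor n/4\rfloor$, $\tau:=\gamma^m$ and $s:=1-\theta/8$. Take $\mathcal G:=\mathcal G_{m,n}$ from Proposition 5, using Corollary 1.

Let $\tilde\vartheta_x$ be the part of $\vartheta_x$ that comes from words $w\in\mathcal G$. The remaining part has mass at most $Ce^{-cn}$. By (2.7),

$$\int_0^1\|\chi_N*\tilde\vartheta_x\|_2^2\,dx=\mathrm E\Big[I(w,w'\in\mathcal G)\int_0^1N\Psi''(N\Delta(u))\,du\Big]. \tag{5.2}$$

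Take a smooth $\zeta:\mathbb R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Split the inner integral using $1=\zeta(\Delta'/\tau)+(1-\zeta(\Delta'/\tau))$.

Since $\Psi$ has compact support, (4.4) bounds the contribution of the first term to (5.2) by

$$CN\gamma^{ns+\theta m}\le C\gamma^{n\theta/8}.$$

For the second term put $h(t):=(1-\zeta(t/\tau))/t$, so that $|h|+|h'|\le C\tau^{-2}$. This part of the inner integral equals

$$\int_0^1\big(\Psi'(N\Delta)\big)'\,h(\Delta')\,du.$$

Integrate by parts and use $|\Delta''|\le2A$. The result is bounded in absolute value by

$$C\tau^{-2}\Big(I(|\Delta(0)|\le C\gamma^n)+I(|\Delta(1)|\le C\gamma^n)+\int_0^1I(|\Delta(u)|\le C\gamma^n)\,du\Big).$$

By (4.2) with $(i,j)=(m,n)$, the expectation of this expression over $w\in\mathcal G$ is at most $C\gamma^{-2m+(n-m)s}$. Since $s\ge7/8$ and $m\le n/4$, this is at most $C\gamma^{n/8}$.

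Thus (5.2) is at most $C\gamma^{n\theta/8}$. All the functions $\chi_N*\tilde\vartheta_x$ are supported in one bounded interval. The Cauchy–Schwarz inequality therefore gives

$$\int_0^1\|\vartheta_x\|_{(N)}\,dx\le CN^{-c}. \tag{5.3}$$

*Step 2: every $x$.* Let $k$ be the least integer with $N\le(b^{1/2}/\gamma)^k$, and put $M:=N\gamma^k$. Then $M\asymp b^{k/2}$. By (2.1),

$$\|\vartheta_x\|_{(N)}\le b^{-k}\sum_{w\in\Lambda^k}\|\vartheta_{x_k(w)}\|_{(M)}.$$

By (2.6), the function $u\mapsto\|\vartheta_u\|_{(M)}$ is $CM$-Lipschitz. The right side above is a Riemann sum of this function with mesh $b^{-k}$. By (5.3) it is at most $CM^{-c}+CMb^{-k}$. As $M$ is comparable to a fixed positive power of $N$, this proves (5.1). Theorem 1 is proved. ∎

## 6. Local times of Weierstrass-type functions

For $g:[0,1]\to\mathbb R$, let $\mu_g$ be the occupation measure of $W+g$ on $[0,1]$.

**Theorem 2.** *Let $b\ge2$ be an integer and $\lambda=b^{-\alpha}$ with $0<\alpha<1$. Let $\phi$ be real analytic and $1$-periodic, and suppose that $W$ in (1.1) is not real analytic. For every $\beta\in(\alpha,1]$ there is $p>1$ such that the following holds for all $g$ with $[g]_\beta<\infty$, where $F:=W+g$.*

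*(i) The measure $\mu_g$ has a density $f_g\in L^p$, and $\|f_g\|_p$ is bounded on bounded sets of $[g]_\beta$.*

*(ii) We have $f_g>0$ a.e. on the interval $F([0,1])$.*

*(iii) For a.e. $y\in F([0,1])$, the set $\{x\in[0,1]:F(x)=y\}$ has Hausdorff and box dimension $1-\alpha$.*

**Remark 1.** The case $g=0$ gives the local time of $W$ itself. Linear $g$ show that every orthogonal projection of the natural measure on the graph of $W$ is absolutely continuous. The example $g=-W$ shows that $\beta=\alpha$ cannot be allowed.

*Proof.* Put $\psi:=\phi'$ and $\gamma:=b^{\alpha-1}$. By Example 3.1, Corollary 1 applies. Recall that $W$ is $\alpha$-Hölder.

For $w\in\Lambda^n$, the map $u\mapsto u_n(w)$ sends $[0,1]$ onto a $b$-adic interval $I_w$ of length $b^{-n}$. Each such interval arises from exactly one $w$. From (1.1),

$$(W+g)(u_n)=\lambda^n(W+g_w)(u), \tag{6.1}$$

where

$$g_w(u):=\Gamma_w(u)+\lambda^{-n}g(u_n),\qquad\Gamma_w(u):=\sum_{k=1}^n\lambda^{-k}\phi(u_k),\qquad\Gamma_w'=\gamma S_n(\cdot,w).$$

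In particular, $[g_w]_\beta\le A+[g]_\beta$ for all $w$.

**Proof of (i).** By Proposition 3 it suffices to show that

$$\|\mu_g\|_{(N)}\le C(1+[g]_\beta)N^{-c} \tag{6.2}$$

for large $N$, with $C,c$ independent of $g$. Let $\varepsilon>0$ be small, to be fixed below. Take the sets $G_n$ given by $\mathcal P(1-\varepsilon)$.

*Step 1: well-balanced scaling.* Let $n$ be the least integer with $N\le b^{n(\alpha+\beta)/2}$, and put $M:=N\lambda^n$. Then $M\asymp b^{n(\beta-\alpha)/2}$ and

$$\gamma^n\le b^{-n(\beta-\alpha)}\le M^{-2},\qquad\gamma^{-n}\le CM^R,\qquad R:=\frac{2(1-\alpha)}{\beta-\alpha}.$$

The oscillation of $g_w-\Gamma_w$ is at most $[g]_\beta M^{-2}$. So (6.1) and (2.6) give, with $w$ uniform on $\Lambda^n$,

$$\|\mu_g\|_{(N)}\le\mathrm E\|\mu_{\Gamma_w}\|_{(M)}+C[g]_\beta M^{-1}. \tag{6.3}$$

*Step 2: unbalanced scaling.* Choose $k$ with $b^k\le M<b^{k+1}$. Put

$$h:=b^{-k},\qquad r:=b^{-\lceil2k/3\rceil}\asymp M^{-2/3},\qquad\Omega:=\bigcup_{v\in G_k}I_v .$$

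Then $|[0,1]\setminus\Omega|\le Ce^{-ck}$.

Let $J$ range over the $b$-adic intervals of length $r$ in $[0,1]$, and let $u_J$ be the left endpoint of $J$. Let $\mu_{J,t}$ be the image of Lebesgue measure on $J\cap\Omega$ under $u\mapsto W(u)+tu$.

On $J$, the function $\Gamma_w$ differs by $O(r^2)$ from a line with slope $\Gamma_w'(u_J)$. Put $t_J:=\Gamma_w'(u_J)+\upsilon$, where $\upsilon$ is uniform on $[0,\gamma^n]$ and independent of $w$. By (2.6),

$$\|\mu_{\Gamma_w}\|_{(M)}\le\sum_J\|\mu_{J,t_J}\|_{(M)}+Ce^{-ck}+CM(r^2+r\gamma^n).$$

The last term is at most $CM^{-1/3}$.

By (4.1), the law of $t_J$ restricted to the event $\{w\in G_n\}$ has a density bounded by $C\gamma^{-n\varepsilon}$. It is supported in $[-A-1,A+1]$. The measures $\mu_{J,t}$ do not depend on $w$. Therefore

$$\mathrm E\|\mu_{\Gamma_w}\|_{(M)}\le CM^{R\varepsilon}\sum_J\int_{-A-1}^{A+1}\|\mu_{J,t}\|_{(M)}\,dt+C\big(e^{-cn}+e^{-ck}+M^{-1/3}\big). \tag{6.4}$$

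*Step 3: averaging over the slope.* Fix $\omega\in C_c^\infty(\mathbb R)$ with $\omega\ge0$ and $\omega=1$ on $[-A-1,A+1]$. Let $\nu$ be the image of Lebesgue measure on $\Omega$ under $u\mapsto(u,W(u))$. Let $\nu_J$ be its part lying over $J$. By (2.7),

$$\int\|\chi_M*\mu_{J,t}\|_2^2\,\omega(t)\,dt=\iint\mathcal K(z-z')\,\nu_J(dz)\nu_J(dz'),$$

where

$$\mathcal K(z):=\int M\Psi''(M(z_2+tz_1))\,\omega(t)\,dt .$$

We have $|\mathcal K|\le CM$, and $\mathcal K(z)=0$ unless $|z_2|\le C(|z_1|+1/M)$. For $z_1\ne0$, two integrations by parts give

$$|\mathcal K(z)|=\frac1{Mz_1^2}\Big|\int\Psi(M(z_2+tz_1))\,\omega''(t)\,dt\Big|\le CM(M|z_1|)^{-3}.$$

Hence $|\mathcal K(z)|\le CM(1+M|z|)^{-3}$.

Let $Q$ range over the half-open squares of the grid $h\mathbb Z^2$. The function $(1+|i|)^{-3}$ is summable over $i\in\mathbb Z^2$. So the double integral above is at most $CM\sum_Q\nu_J(Q)^2$.

For $|t|\le A+1$, the function $\chi_M*\mu_{J,t}$ is supported in an interval of length $Cr^\alpha$. There are $1/r$ intervals $J$. The Cauchy–Schwarz inequality now yields

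$$\sum_J\int_{-A-1}^{A+1}\|\mu_{J,t}\|_{(M)}\,dt\le C\Big(r^{\alpha-1}M\sum_Q\nu(Q)^2\Big)^{1/2}. \tag{6.5}$$

*Step 4: the mass of squares.* Two points of the graph in the same square $Q$ lie over the same interval $I_v$, $v\in\Lambda^k$, and their heights differ by at most $h$. Note that $h\lambda^{-k}=\gamma^k$. By (6.1) with $g=0$, and with $v$ uniform on $\Lambda^k$,

$$\sum_Q\nu(Q)^2\le h\int_0^1\!\!\int_0^1\mathrm P\big(v\in G_k,\ |W(u)-W(u')+\Gamma_v(u)-\Gamma_v(u')|\le\gamma^k\big)\,du\,du'.$$

We have $\Gamma_v(u)-\Gamma_v(u')=\gamma(u-u')\int S_k(\cdot,v)\,d\rho$, where $\rho$ is uniform between $u$ and $u'$. So (4.1) bounds the probability by $\min\{1,\,C\gamma^{k(1-\varepsilon)}/|u-u'|\}$. Since $\gamma^k=h^{1-\alpha}$, it follows that

$$\sum_Q\nu(Q)^2\le Chk\gamma^{k(1-\varepsilon)}\le CM^{-1-(1-\alpha)(1-2\varepsilon)}.$$

As $r\asymp M^{-2/3}$, the right side of (6.5) is at most $CM^{-(1-\alpha)(1/6-\varepsilon)}$.

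Fix $\varepsilon$ so small that $R\varepsilon<(1-\alpha)(1/6-\varepsilon)$. Then (6.4) is at most $CM^{-c}$. Since $M$ is comparable to a fixed positive power of $N$, (6.3) gives (6.2).

**Proof of (ii).** By (i), $\sup_w\|f_{g_w}\|_p<\infty$, the supremum being over all finite words. By (6.1), the image under $F$ of normalized Lebesgue measure on $I_w$, $w\in\Lambda^n$, has density $\lambda^{-n}f_{g_w}(\lambda^{-n}\,\cdot)$.

Suppose that $Z:=\{y\in F([0,1]):f_g(y)=0\}$ has positive measure. Take a density point $y\in Z$ and a point $x$ with $F(x)=y$. For each $n$ choose $w\in\Lambda^n$ with $x\in I_w$.

The set $F^{-1}(Z)$ is null and $F$ is $\alpha$-Hölder. So the probability density above is carried by $[y-C\lambda^n,y+C\lambda^n]\setminus Z$, a set of measure $o(\lambda^n)$. Hölder's inequality gives

$$1\le\|f_{g_w}\|_p\cdot o(1)^{1-1/p}\to0,$$

a contradiction.

**Proof of (iii).** Let $\mathcal N_n(y)$ be the number of $w\in\Lambda^n$ with $y\in F(I_w)$. Then

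$$\int\mathcal N_n(y)\,dy\le Cb^n\lambda^n=Cb^{n(1-\alpha)}.$$

By Markov's inequality and the Borel–Cantelli lemma, a.e. level set has upper box dimension at most $1-\alpha$.

For the lower bound, disintegrate Lebesgue measure on $[0,1]$ along $F$. This gives probability measures $\nu^y$ carried by $\{F=y\}$. For $\mu_g$-a.e. $y$, all $n$ and all $w\in\Lambda^n$,

$$\nu^y(I_w)=b^{-n(1-\alpha)}f_{g_w}(\lambda^{-n}y)/f_g(y).$$

Let $w(x,n)\in\Lambda^n$ label the interval that contains $x$. For every $\delta>0$,

$$\big|\{x:f_{g_{w(x,n)}}(\lambda^{-n}F(x))>b^{\delta n}\}\big|=b^{-n}\sum_{w\in\Lambda^n}\int f_{g_w}\,I(f_{g_w}>b^{\delta n})\le Cb^{-\delta n(p-1)}.$$

This is summable in $n$. Hence, for $\mu_g$-a.e. $y$ and $\nu^y$-a.e. $x$,

$$\liminf_{n\to\infty}\frac{\log\nu^y(I_{w(x,n)})}{\log b^{-n}}\ge1-\alpha .$$

By the mass distribution principle, $\{F=y\}$ has Hausdorff dimension at least $1-\alpha$ for $\mu_g$-a.e. $y$. By (ii), the same holds for Lebesgue-a.e. $y\in F([0,1])$. Theorem 2 is proved. ∎

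## 7. Concluding comments

1. Theorem 1 contains the case $b\gamma>1$ of the dimension theorem in [14]. Theorem 2(iii), together with Marstrand's slicing inequality, shows that the graph of $W$ has Hausdorff dimension $2-\alpha$, which is the dimension theorem in [15]. Those papers rely on Hochman's inverse theorem for entropy. The proofs above do not.

2. Our exponent $p>1$ is not explicit, because Proposition 4 gives no rate in terms of $L$. For the particular $\psi$ treated in [16, 17], those papers give the stronger conclusion $p=2$. We do not know whether the local time of $W$ is always square integrable or continuous. Nor do we know whether Theorem 2(iii) holds at every interior level.

3. The condition $b\gamma>1$ enters the key estimate through Case 1 of Proposition 5. For $b\gamma<1$ the map $T$ contracts area, and $\vartheta$ is singular. The boundary case $b\gamma=1$ is not treated here.

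4. Analyticity is used in Sec. 4–6 only through Proposition 2 and its consequence (2.5). Theorem 1(ii) therefore holds for any periodic $\psi\in C^2$ for which the conclusions of Proposition 2 can be verified.
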